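\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Cone}{\mathsf{C}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\lip}{lip}

\begin{document}

\title[Minimizers of the upper gradient energy]{H\"older continuity of upper gradient energy minimizers from non-collapsed $\RCD(K,N)$ spaces to Banach and Busemann spaces}
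\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that minimizers of the upper gradient (Reshetnyak) $p$-energy on a non-collapsed $\RCD(K,N)$ space are locally H\"older continuous, with no singular set, for every $1<p<\infty$ and in every dimension. The target can be any complete metric space with a conical geodesic bicombing, for instance a Banach, Busemann, $\CAT(0)$ or injective space. The H\"older exponent depends only on $N$ and $p$. We also show that continuity can fail on a source which is bi-Lipschitz to $\R^n$, so that volume doubling and a Poincar\'e inequality are not enough.

The proof compares the map with extensions of small positive degree on a limit cone, and uses the heat flow to carry these competitors back to the source.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper settles the interior continuity problem for minimizers of the upper gradient energy, when the source is a non-collapsed space with Ricci curvature bounded below and the target is non-positively curved in a weak sense that includes all Banach spaces.
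\medskip

A Sobolev map $u$ from a metric measure space $(X,\dist,\meas)$ to a metric space $Y$ has a minimal weak upper gradient $g_u$, see \cite{Re97,HKST15}. The corresponding energy is
\begin{equation}\label{eq:energy}
E_p(u):=\int g_u^p\di\meas\, .
\end{equation}
For a smooth map from $\R^n$ to a normed space, $g_u$ is the operator norm of the differential. Unlike the Korevaar-Schoen energy \cite{KS93}, the functional \eqref{eq:energy} can be defined without any structure on the source. Its minimizers are known to exist in great generality, by work of Ohta \cite{Oh04}, Guo-Wenger \cite{GW20} and Guo-Huang-Wang-Xu \cite{GHWX}.

Much less is known about their regularity. Real-valued minimizers are H\"older continuous on doubling spaces with a Poincar\'e inequality, by Kinnunen-Shanmugalingam \cite{KiSh01}. For maps, Morrey's embedding applies when $p$ exceeds the dimension of the source. The borderline case is treated by Lytchak-Wenger \cite{LW16} for discs and very general targets, and by Guo-Xiang \cite{GX19} for $\CAT(0)$ targets. To our knowledge, continuity for general $p$ below the dimension was open even for Euclidean sources.

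In that range two obstacles appear. First, vector-valued minimizers of convex functionals can be unbounded \cite{SY02}, and the integrand in \eqref{eq:energy} is neither differentiable nor strictly convex. Second, the regularity theory for the Korevaar-Schoen energy with $\CAT(0)$ targets (see \cite{KS93,ZZ18,HZZ26} and the references therein) starts from the subharmonicity of convex functions of the map. For \eqref{eq:energy} this property is lost, already for Euclidean targets. For instance, $u(x)=(x_1,f(x_2))$ is a minimizer for every $1$-Lipschitz function $f$, because its first component is a minimizer with the same energy density.
\medskip

Our main result is the following. We call a complete metric space \emph{barycentric} if it is a $1$-Lipschitz retract of a closed convex subset of a Banach space. Every complete space with a conical geodesic bicombing is barycentric, see Section \ref{sub:maps}.

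\begin{theorem}\label{thm:main}
Let $N\ge 2$ be an integer and let $1<p<\infty$. There exists $\alpha=\alpha(N,p)\in(0,1)$ with the following property. Let $(X,\dist,\meas)$ be a non-collapsed $\RCD(K,N)$ space, let $Y$ be barycentric, and let $u:\Omega\to Y$ be a $p$-minimizer on an open set $\Omega\subset X$. Then $u$ has a locally $\alpha$-H\"older representative. More precisely, suppose that
\begin{equation*}
B_{4R}(x_0)\Subset\Omega\, ,\qquad KR^2\ge -1\, ,\qquad \meas(B_R(x_0))\ge v_0R^N>0\, .
\end{equation*}
Then for all $x,y\in B_R(x_0)$ and $o\in Y$,
\begin{equation}\label{eq:main}
\dist_Y(u(x),u(y))\le C(N,p,v_0)\left(\frac{\dist(x,y)}{R}\right)^{\alpha}\left(\fint_{B_{4R}(x_0)}\dist_Y^p(u,o)\di\meas\right)^{1/p}.
\end{equation}
\end{theorem}

The admissible sources include $\R^N$, complete Riemannian manifolds with a lower Ricci bound, their non-collapsed limits, and Alexandrov spaces. No constant depends on the target, which need not be locally compact, smooth or strictly convex. Letting $R\to\infty$ in \eqref{eq:main} gives a Liouville theorem.

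\begin{corollary}\label{cor:Liouville}
Let $X$ be a non-collapsed $\RCD(0,N)$ space with Euclidean volume growth and let $Y$ be barycentric. If $u:X\to Y$ is a $p$-minimizer and $\dist_Y(u(x),o)/\dist(x,x_0)^\alpha\to0$ as $\dist(x,x_0)\to\infty$, then $u$ is constant.
\end{corollary}

H\"older estimates for scalar problems survive bi-Lipschitz changes of the source. Our second result shows that Theorem \ref{thm:main} does not.

\begin{theorem}\label{thm:example}
Let $n\ge 3$ and $1<p<n$. There are a geodesic distance $\dist$ on $\R^n$, bi-Lipschitz to the Euclidean one, a finite-dimensional normed space $V$, and a bounded $p$-minimizer $u:(\R^n,\dist,\mathcal L^n)\to V$ which has no continuous representative.
\end{theorem}

We do not know whether Theorem \ref{thm:main} holds on collapsed $\RCD(K,N)$ spaces. We make no claim about the optimal exponent or about Lipschitz continuity.

\subsection*{Strategy of the proof}

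Suppose first that $X=\R^N$, that $Y$ is a Banach space and that $p<N$. Comparing $u$ on $B_1$ with the $0$-homogeneous extension of its trace gives
\begin{equation*}
\int_{B_1}g_u^p\le\frac1{N-p}\int_{\partial B_1}g_u^p\, .
\end{equation*}
This is the usual monotonicity formula, as in \cite{SU82}. By Morrey's growth lemma, any definite improvement of the constant implies H\"older continuity. We therefore use an extension of small degree $\kappa>0$,
\begin{equation*}
w(\rho z):=o+\rho^\kappa(u(z)-o)\, ,\qquad z\in\partial B_1\, .
\end{equation*}
Radial and tangential directions are orthogonal \emph{in the source}. Hence the triangle inequality in $Y$ and the Cauchy-Schwarz inequality give
\begin{equation}\label{eq:model}
\int_{B_1}g_w^p\le\frac1{N-p+p\kappa}\int_{\partial B_1}\left(g_u^2+\kappa^2|u-o|^2\right)^{p/2}.
\end{equation}
The gain is of first order in $\kappa$. By the Poincar\'e inequality on the sphere, the loss is of higher order, whatever the norm of $Y$. Comparison arguments of this type go back to Morrey \cite{Mo48} and are used in \cite{LW16}. Improving on the homogeneous extension is also the principle behind epiperimetric inequalities \cite{We99}.
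\smallskip

A non-collapsed space is close to a cone at all but boundedly many scales, a fact exploited systematically by Cheeger-Naber \cite{CN13}. This closeness holds only in the Gromov-Hausdorff sense, so the competitor transplanted from the cone is discontinuous. A partition of unity would regularize it at the price of a multiplicative constant in the energy, and this would erase the small gain in \eqref{eq:model}.

We regularize with the heat flow instead. Each scalar component of the competitor is split, by inf-convolution, into a Lipschitz part with the correct slope and a small remainder. The Bakry-\'Emery estimate preserves the slope of the first part, and the smoothing effect of the flow removes the second. Since the pointwise Lipschitz bound for a map follows from bounds for its scalar components, nothing depends on $Y$. For real-valued functions, the heat flow is a standard tool in the stability theory of energies \cite{GMS15,AH17}. We never take a limit of the maps or of the targets: only scalar quantities are passed to the limit.

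\section{Preliminaries}

We fix notation and state the results from the literature that we use. The slope of a map $f$ at $x$ is denoted by $\lip f(x)$, and the norm of a Banach space by $|\cdot|$.

\subsection{Heat flow and cones}

A non-collapsed $\RCD(K,N)$ space is an $\RCD(K,N)$ space with $\meas=\mathcal H^N$, see \cite{DPG18}. All $\RCD(K,N)$ spaces are proper and geodesic, and satisfy the Bishop-Gromov inequality.

Let $X$ be an $\RCD(-1,N)$ space. Its heat flow $P_t$ has a continuous symmetric kernel $p_t(x,y)$ of total mass one, and it is strongly continuous on $L^p$ for $p<\infty$. For $0<t\le1$ the following estimates hold at every point:
\begin{align}
\lip P_tf&\le e^{t}P_t(\lip f) &&\text{for bounded Lipschitz $f$}\, ,\label{eq:BE}\\
\lip P_tf&\le 2t^{-1/2}\big(P_t(f^2)\big)^{1/2} &&\text{for bounded Borel $f$}\, ,\label{eq:rev}\\
\int\dist^a(x,y)\,p_t(x,y)\di\meas(y)&\le C(a,N)\,t^{a/2} &&\text{for $a>0$}\, .\label{eq:mom}
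\end{align}
See \cite{Sa14} for \eqref{eq:BE} and \cite{AGS14} for \eqref{eq:rev}. The bound \eqref{eq:mom} follows from the Gaussian estimates in \cite{JLZ16}.

If $X$ is also non-collapsed, let $\cV(x,r)$ be the ratio between $\meas(B_r(x))$ and the volume of an $r$-ball in the $N$-dimensional model space of Ricci curvature $-1$. Then $r\mapsto\cV(x,r)$ is non-increasing and $0<\cV\le 1$, see \cite{DPG18}.

\begin{theorem}[\cite{DPG16,DPG18,Ke15}]\label{thm:cone}
Let $(X_k,\dist_k,\meas_k,x_k)$ be pointed non-collapsed $\RCD(K_k,N)$ spaces with $N\ge2$ and $K_k\to0$. Assume that there is $c>0$ such that $\meas_k(B_\rho(x_k))\to c\rho^N$ for every $\rho>0$. Then a subsequence converges in the pointed measured Gromov-Hausdorff sense to an $\RCD(0,N)$ space $(\Cone,\dist,\meas)$ which is a metric cone, pointed at its vertex. The cross-section $(Z,\dist_Z,\nu)$ is an $\RCD(N-2,N-1)$ space of diameter at most $\pi$, and $\meas=\rho^{N-1}\di\rho\otimes\nu$.
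\end{theorem}

Points of $\Cone$ are written $y=(\rho,z)$. We set $|y|:=\rho$ and $B_r:=\{|y|<r\}$. The convergence is always realized in a common proper metric space. By \cite{AHT18}, the heat kernels converge:
\begin{equation}\label{eq:kernel}
p^{X_k}_t(y_k,y_k')\to p^{\Cone}_t(y,y')\qquad\text{whenever $y_k\to y$ and $y_k'\to y'$}\, .
\end{equation}

\subsection{Sobolev maps and minimizers}\label{sub:maps}

We follow \cite{HKST15} for the Newtonian spaces $N^{1,p}(\Omega;V)$ of maps into a Banach space $V$. Maps into a metric space are treated through an isometric embedding, and $g_u$ does not depend on the embedding. If $u$ is locally Lipschitz, then $g_u\le\lip u$. If $\chi$ is Lipschitz with values in $[0,1]$, then
\begin{equation}\label{eq:leibniz}
g_{\chi w+(1-\chi)u}\le\chi g_w+(1-\chi)g_u+|w-u|\lip\chi\, .
\end{equation}

An $\RCD(-1,N)$ space supports a local $(1,1)$-Poincar\'e inequality \cite{Ra12}. We use three consequences, see \cite[Chapters 8 and 9]{HKST15} and \cite{Ch99}. The constants depend only on $N$ and $p$, and not on $V$.

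First, for every ball $B$ of radius $r\le1$,
\begin{equation}\label{eq:poincare}
\int_B|u-u_B|^p\di\meas\le Cr^p\int_Bg_u^p\di\meas\, ,\qquad u_B:=\fint_Bu\di\meas\, .
\end{equation}
Second, let $\mathcal M$ be the maximal operator over radii at most $1$, which is bounded on $L^p$. If $u\in N^{1,p}(X;V)$, then outside a null set
\begin{equation}\label{eq:hajlasz}
|u(x)-u(y)|\le C\dist(x,y)\big(\mathcal Mg_u(x)+\mathcal Mg_u(y)\big)\qquad\text{if $\dist(x,y)\le1/4$}\, .
\end{equation}
Third, Lipschitz functions are dense in $N^{1,p}(X;\R)$, and they satisfy $g_f=\lip f$ almost everywhere.

\begin{definition}
A map $u\in N^{1,p}_{\rm loc}(\Omega;Y)$ is a \emph{$p$-minimizer} if
\begin{equation*}
\int_Fg_u^p\di\meas\le\int_Fg_w^p\di\meas
\end{equation*}
whenever $F\subset\Omega$ is compact and $w\in N^{1,p}_{\rm loc}(\Omega;Y)$ agrees with $u$ outside $F$.
\end{definition}

A \emph{conical geodesic bicombing} on $Y$ is a choice of constant speed geodesics $\gamma_{xy}:[0,1]\to Y$ from $x$ to $y$ such that
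\begin{equation*}
\dist_Y(\gamma_{xy}(t),\gamma_{x'y'}(t))\le(1-t)\dist_Y(x,x')+t\,\dist_Y(y,y')\, .
\end{equation*}
Banach, Busemann, $\CAT(0)$ and injective spaces all have one. A complete space with such a bicombing admits a barycenter map, which is $1$-Lipschitz for the Wasserstein distance $W_1$ and sends $\delta_y$ to $y$. See \cite{Ba18}, after \cite{Na13}. Finitely supported probability measures with the distance $W_1$ form a convex subset of a normed space. Extending the barycenter map to its completion shows that $Y$ is barycentric.

\begin{remark}\label{rm:convex}
Let $Y$ be a $1$-Lipschitz retract of a closed convex set $\cK\subset V$. Composition with the retraction does not increase upper gradients, so a $p$-minimizer into $Y$ is also a $p$-minimizer into $\cK$. In the proof of Theorem \ref{thm:main} we therefore take $Y=\cK$. Averages of $\cK$-valued maps, including their heat flows, are Bochner integrals and take values in $\cK$.
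\end{remark}

\section{Auxiliary results}

This section contains a Caccioppoli inequality, two smoothing lemmas and the computation on cones. In the first three lemmas $X$ is an $\RCD(-1,N)$ space.

\begin{lemma}\label{lem:cacc}
Let $u:\Omega\to\cK$ be a $p$-minimizer, let $o\in\cK$, and let $\zeta:\Omega\to[0,1]$ be Lipschitz with compact support. Then
\begin{equation*}
\int\zeta^pg_u^p\di\meas\le p^p\int|u-o|^p(\lip\zeta)^p\di\meas\, .
\end{equation*}
\end{lemma}

\begin{proof}
Set $w:=(1-\zeta^p)u+\zeta^po$. By \eqref{eq:leibniz} and the convexity of $s\mapsto s^p$,
\begin{equation*}
g_w^p\le\left((1-\zeta^p)g_u+p\zeta^{p-1}|u-o|\lip\zeta\right)^p\le(1-\zeta^p)g_u^p+p^p|u-o|^p(\lip\zeta)^p\, .
\end{equation*}
Integrate over the support of $\zeta$ and use minimality.
\end{proof}

\begin{lemma}\label{lem:sobolev}
Let $u\in N^{1,p}(X;V)$ and $g\in L^p(X)$ have bounded support, with $g\ge g_u$, and let $0<t\le1$. Then for all $x,y\in X$,
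\begin{equation}\label{eq:sob1}
|P_tu(x)-P_tu(y)|\le\dist(x,y)\max_{\overline B_{\dist(x,y)}(x)}e^tP_tg\, .
\end{equation}
Moreover,
\begin{equation}\label{eq:sob2}
\|P_tu-u\|_{L^p}\le C(N,p)\sqrt t\,\big(\|u\|_{L^p}+\|g\|_{L^p}\big)\, .
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell\in V^*$ have norm at most one and set $f:=\ell\circ u$, so that $g_f\le g$. Approximate $f$ in $N^{1,p}$ by Lipschitz functions $f_j$ supported in a fixed ball. Then $P_tf_j\to P_tf$ and $P_t(\lip f_j)\to P_tg_f$ locally uniformly. Integrate \eqref{eq:BE} for $f_j$ along a geodesic from $x$ to $y$, let $j\to\infty$ and take the supremum over $\ell$. This gives \eqref{eq:sob1}.

By \eqref{eq:hajlasz}, the function $h:=C\mathcal Mg+4|u|$ satisfies
\begin{equation*}
|u(x)-u(y)|\le\dist(x,y)\big(h(x)+h(y)\big)
\end{equation*}
for all $x,y$ outside a null set. Jensen's inequality, the symmetry of the kernel and \eqref{eq:mom} yield
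\begin{equation*}
\|P_tu-u\|_{L^p}^p\le2^p\iint h^p(x)\,\dist^p(x,y)\,p_t(x,y)\di\meas(y)\di\meas(x)\le Ct^{p/2}\|h\|_{L^p}^p\, ,
\end{equation*}
which proves \eqref{eq:sob2}.
\end{proof}

The next lemma turns a Lipschitz bound with an additive error into a true slope bound. The essential point is that the factor in front of $L$ in \eqref{eq:coarse1} tends to one as $s\downarrow0$.

\begin{lemma}\label{lem:coarse}
Let $w:X\to V$ be a Borel map with finite range and $|w|\le M$. Assume that, for some $x\in X$, $\sigma>0$ and $L,\eps\ge0$,
\begin{equation*}
|w(y)-w(y')|\le L\,\dist(y,y')+\eps\qquad\text{for all $y,y'\in B_\sigma(x)$}\, .
\end{equation*}
Then for $0<s\le1$ the map $P_sw$ is Lipschitz and, with $C=C(N)$,
\begin{align}
\lip(P_sw)(x)&\le e^sL+C\left(\frac{\eps}{\sqrt s}+\frac{M\sqrt s}{\sigma^2}\right),\label{eq:coarse1}\\
|P_sw(x)-w(x)|&\le\eps+C\sqrt s\left(L+\frac M\sigma\right).\label{eq:coarse2}
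\end{align}
\end{lemma}

\begin{proof}
Let $\ell\in V^*$ have norm at most one and set $f:=\ell\circ w$. By \eqref{eq:rev}, $P_sf$ is $2Ms^{-1/2}$-Lipschitz. Hence so is $P_sw$.

Let $\tilde f$ be the truncation to $[-M,M]$ of the inf-convolution
\begin{equation*}
y\mapsto\inf_{y'\in B_\sigma(x)}\{f(y')+L\,\dist(y,y')\}\, .
\end{equation*}
Then $\tilde f$ is $L$-Lipschitz on $X$. The remainder $h:=f-\tilde f$ satisfies $|h|\le\eps$ on $B_\sigma(x)$ and $|h|\le2M$ everywhere. By \eqref{eq:mom} with $a=4$,
\begin{equation*}
P_s(h^2)\le\eps^2+CM^2s^2\sigma^{-4}\qquad\text{on $B_{\sigma/2}(x)$}\, .
\end{equation*}
Apply \eqref{eq:BE} to $\tilde f$ and \eqref{eq:rev} to $h$. It follows that $\lip P_sf$ is bounded on $B_{\sigma/2}(x)$ by the right-hand side of \eqref{eq:coarse1}. Integrating along geodesics issuing from $x$ and taking the supremum over $\ell$, we obtain \eqref{eq:coarse1}.

Finally, $|w(y)-w(x)|\le\eps+(L+2M/\sigma)\dist(x,y)$ for every $y\in X$. So \eqref{eq:coarse2} follows from \eqref{eq:mom} with $a=1$.
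\end{proof}

We now fix the exponents. Until the end of Section \ref{sec:decay} we assume that $1<p\le N$.

Let $Z$ be a cross-section as in Theorem \ref{thm:cone}. It has non-negative Ricci curvature and diameter at most $\pi$. After rescaling, \eqref{eq:poincare} gives a constant $A=A(N,p)$ such that
\begin{equation}\label{eq:section}
\fint_Z\int_Z|\Psi(z)-\Psi(z')|^p\di\nu(z)\di\nu(z')\le A^p\int_Z(\lip\Psi)^p\di\nu
\end{equation}
for every Lipschitz map $\Psi$ from $Z$ to a Banach space. Set $q:=\min\{p,2\}$. Since $q>1$, we can choose $\kappa=\kappa(N,p)\in(0,1)$ so small that
\begin{equation}\label{eq:beta}
\beta:=\frac{N-p+p\kappa}{\left(1+(2A\kappa)^q\right)^{p/q}}>N-p\, .
\end{equation}
We define $\alpha\in(0,1/2)$ by $\beta=N-p+2p\alpha$.

For $0<r<1/2$ we introduce on $\Cone$ the maps
\begin{equation}\label{eq:Pilambda}
\Pi(\rho,z):=(\max\{\rho,r\},z)\, ,\qquad\lambda(\rho,z):=\min\left\{1,\big(2(\rho/r)^\kappa-1\big)_+\right\}.
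\end{equation}
The value of $\Pi$ at the vertex is an arbitrary point of $\partial B_r$. Notice that $\lambda$ is Lipschitz and vanishes near the vertex.

\begin{lemma}\label{lem:cone}
Let $G:\Cone\to[0,\infty)$ be continuous and let $D$ be a pseudo-distance on $\overline B_2$ such that
\begin{equation}\label{eq:DG}
D(y,y')\le\dist(y,y')\max_{\overline B_{\dist(y,y')}(y)}G\, .
\end{equation}
For every $r\in(0,1/2)$ there is $y_0\in\partial B_r$ with the following property. Set
\begin{align*}
\Theta(y,y')&:=\lambda(y)\,D(\Pi y,\Pi y')+|\lambda(y)-\lambda(y')|\,D(\Pi y',y_0)\, ,\\
\Lambda(x)&:=\limsup_{y,y'\to x,\ y\ne y'}\frac{\Theta(y,y')}{\dist(y,y')}\, .
\end{align*}
Then $\Lambda$ is bounded and upper semicontinuous on $\overline B_2$, it satisfies $\Lambda(x)\le G(x)$ if $|x|>r$, and
\begin{equation}\label{eq:coneest}
\int_{B_r}\Lambda^p\di\meas\le\frac{r^N}{\beta}\int_ZG^p(r,z)\di\nu(z)\, .
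\end{equation}
\end{lemma}

\begin{proof}
Define $\Psi:Z\to C(Z)$ by $\Psi(z):=D((r,z),(r,\cdot))$. Then
\begin{equation*}
\|\Psi(z)-\Psi(z')\|_\infty=D((r,z),(r,z'))\, ,\qquad\lip\Psi(z)\le rG(r,z)\, .
\end{equation*}
By \eqref{eq:section} there is $y_0\in\partial B_r$ such that $H(z):=D((r,z),y_0)/r$ satisfies
\begin{equation}\label{eq:H}
\|H\|_{L^p(\nu)}\le A\,\|G(r,\cdot)\|_{L^p(\nu)}\, .
\end{equation}

The function $\Lambda$ is upper semicontinuous by its definition. It is bounded, because $\lambda$ vanishes near the vertex and $\Pi$ is Lipschitz outside any neighbourhood of the vertex. Near a point with $|x|>r$ we have $\Theta=D$, so $\Lambda(x)\le G(x)$.

Let $x=(\rho,z)$ with $0<\rho<r$, and let $y=(\rho_1,z_1)$ and $y'=(\rho_2,z_2)$ tend to $x$. Then
\begin{align*}
\dist^2(y,y')&=(1+o(1))\left((\rho_1-\rho_2)^2+\rho^2\dist_Z^2(z_1,z_2)\right),\\
D(\Pi y,\Pi y')&\le(G(r,z)+o(1))\,r\,\dist_Z(z_1,z_2)\, ,\\
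|\lambda(y)-\lambda(y')|&\le\left(2\kappa\rho^{-1}(\rho/r)^\kappa+o(1)\right)|\rho_1-\rho_2|\, .
\end{align*}
Also $\lambda(x)\le(\rho/r)^\kappa$. The Cauchy-Schwarz inequality gives
\begin{equation*}
\Lambda(\rho,z)\le(\rho/r)^{\kappa-1}\left(G^2(r,z)+4\kappa^2H^2(z)\right)^{1/2}.
\end{equation*}
We use $(a^2+b^2)^{1/2}\le(a^q+b^q)^{1/q}$, Minkowski's inequality in $L^{p/q}(\nu)$ and \eqref{eq:H} to get
\begin{equation*}
\int_Z\Lambda^p(\rho,z)\di\nu\le(\rho/r)^{p(\kappa-1)}\left(1+(2A\kappa)^q\right)^{p/q}\int_ZG^p(r,z)\di\nu\, .
\end{equation*}
Integrating against $\rho^{N-1}\di\rho$ on $(0,r)$ and recalling \eqref{eq:beta}, we obtain \eqref{eq:coneest}.
\end{proof}

\section{The key decay estimate}\label{sec:decay}

In this section we show that the energy decays faster than the scale-invariant rate at every scale where the volume ratio is almost constant. Fix $\vartheta=\vartheta(N,p)\in(0,1/2)$ such that $2^\beta\vartheta^{p\alpha}<1$, that is,
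\begin{equation}\label{eq:theta}
(2\vartheta)^\beta<\vartheta^{N-p+p\alpha}\, .
\end{equation}

\begin{proposition}\label{prop:decay}
For every $v_1>0$ there is $\eps=\eps(N,p,v_1)\in(0,1)$ with the following property. Let $X$ be a non-collapsed $\RCD(-1,N)$ space, let $u:\Omega\to\cK$ be a $p$-minimizer, and let $B_R(x)\Subset\Omega$. Assume that
\begin{equation}\label{eq:good}
R\le\eps^2\, ,\qquad\cV(x,R)\ge v_1\, ,\qquad\cV(x,\eps R)-\cV(x,R/\eps)\le\eps\, .
\end{equation}
Then
\begin{equation}\label{eq:decay}
\int_{B_{\vartheta R}(x)}g_u^p\di\meas\le\vartheta^{N-p+p\alpha}\int_{B_R(x)}g_u^p\di\meas\, .
\end{equation}
\end{proposition}

\begin{proof}
We argue by contradiction, in four steps. Step 1 produces a limit energy measure on a cone. Step 2 constructs competitors on the approximating spaces, and Step 3 glues them to the minimizers. Step 4 derives a differential inequality for the limit measure.
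\medskip

\textbf{Step 1.} Suppose that the statement fails along a sequence $\eps\to0$. Rescale each source so that $R=1$. We obtain non-collapsed $\RCD(K_k,N)$ spaces $(X_k,\dist_k,\meas_k,x_k)$ with $-1\le K_k\to0$, and $p$-minimizers $u_k$ with values in closed convex sets $\cK_k\subset V_k$. After dilating and translating the targets,
\begin{equation}\label{eq:contra}
\int_{B_1(x_k)}g_{u_k}^p\di\meas_k=1\, ,\qquad(u_k)_{B_1(x_k)}=0\, ,\qquad\int_{B_\vartheta(x_k)}g_{u_k}^p\di\meas_k>\vartheta^{N-p+p\alpha}\, .
\end{equation}
In particular $0\in\cK_k$. By \eqref{eq:good} and Theorem \ref{thm:cone}, a subsequence of the spaces converges to a cone $\Cone$.

Let $\zeta_k:X_k\to[0,1]$ be $4$-Lipschitz, equal to $1$ on $B_{1/2}(x_k)$ and to $0$ outside $B_{3/4}(x_k)$. Set
\begin{equation*}
\tilde u_k:=\zeta_ku_k\, ,\qquad g_k:=g_{u_k}\mathbf 1_{B_1(x_k)}+4|u_k|\mathbf 1_{B_1(x_k)\setminus B_{1/2}(x_k)}\, .
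\end{equation*}
Then $\tilde u_k$ maps $X_k$ to $\cK_k$ and $g_{\tilde u_k}\le g_k$. On $B_{1/2}(x_k)$ we have $\tilde u_k=u_k$ and $g_k=g_{u_k}$. By \eqref{eq:poincare},
\begin{equation}\label{eq:unif}
\|\tilde u_k\|_{L^p}+\|g_k\|_{L^p}\le C(N,p)\, .
\end{equation}
Along a further subsequence, $g_k\meas_k\rightharpoonup g\meas$ for some $g\in L^p(\Cone)$, and $g_k^p\meas_k\rightharpoonup\mu$ for some finite measure $\mu$ on $\Cone$. Weak lower semicontinuity gives
\begin{equation}\label{eq:mu}
g^p\meas\le\mu\, ,\qquad\mu(B_{1/2})\le1\, ,
\end{equation}
while \eqref{eq:contra} gives
\begin{equation}\label{eq:mulower}
\mu(\overline B_\vartheta)\ge\vartheta^{N-p+p\alpha}\, .
\end{equation}

We also fix maps $\varphi_k:B_2(x_k)\to\overline B_2\subset\Cone$ and $\psi_k:\overline B_2\to X_k$ whose displacements in the common ambient space tend to zero uniformly. We take $\varphi_k$ Borel with finite range.
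\medskip

\textbf{Step 2.} Fix $t\in(0,1]$, $r\in(0,1/2)$ and $\delta>0$ with $r+2\delta<1/2$. Set
\begin{equation*}
v_k:=P_t\tilde u_k:X_k\to\cK_k\, ,\qquad G_t:=e^tP_tg:\Cone\to[0,\infty)\, .
\end{equation*}
By \eqref{eq:kernel}, the functions $e^tP_tg_k$ converge to $G_t$ uniformly on bounded sets. By \eqref{eq:kernel}, \eqref{eq:unif} and \eqref{eq:sob1}, the maps $v_k$ are uniformly bounded and uniformly Lipschitz on $B_3(x_k)$. We apply the Arzel\`a-Ascoli theorem to the scalar functions $|v_k(\cdot)-v_k(\cdot)|$. Along a subsequence, which may depend on $t$,
\begin{equation}\label{eq:Dlimit}
|v_k(\psi_ky)-v_k(\psi_ky')|\to D(y,y')\qquad\text{uniformly for $y,y'\in\overline B_2$}\, .
\end{equation}
Here $D$ is a pseudo-distance, and it satisfies \eqref{eq:DG} with $G=G_t$ by \eqref{eq:sob1}.

Let $y_0$, $\Theta$ and $\Lambda$ be given by Lemma \ref{lem:cone}, and put $o_k:=v_k(\psi_ky_0)$. We define
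\begin{equation*}
w_k(x):=o_k+\lambda(\varphi_kx)\big(v_k(\psi_k\Pi\varphi_kx)-o_k\big)\qquad\text{for $x\in B_2(x_k)$}\, ,
\end{equation*}
and $w_k:=0$ elsewhere. These maps take finitely many values, all in $\cK_k$, and they are uniformly bounded. By the triangle inequality and \eqref{eq:Dlimit},
\begin{equation}\label{eq:wk}
|w_k(x)-w_k(x')|\le\Theta(\varphi_kx,\varphi_kx')+o_k(1)\qquad\text{for $x,x'\in B_2(x_k)$}\, .
\end{equation}
Here and below, $o_k(1)$ denotes a quantity that tends to zero uniformly in the points as $k\to\infty$, with all other parameters fixed.

Let $L:\overline B_2\to\R$ be continuous with $L>\Lambda$. By compactness and the definition of $\Lambda$, there is $\sigma\in(0,1/4)$ such that
\begin{equation*}
\Theta(y,y')\le L(x)\,\dist(y,y')\qquad\text{for all $x\in\overline B_{3/2}$ and $y,y'\in B_{2\sigma}(x)$}\, .
\end{equation*}
By \eqref{eq:wk}, for large $k$ we can apply Lemma \ref{lem:coarse} to $w_k$ at every $x\in B_1(x_k)$, with slope $L(\varphi_kx)$ and error $o_k(1)$. For $s\in(0,1]$, the Lipschitz maps $\bar w_k:=P_sw_k:X_k\to\cK_k$ therefore satisfy on $B_1(x_k)$
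\begin{equation}\label{eq:wbar}
\lip\bar w_k\le e^sL\circ\varphi_k+C'\sqrt s+o_k(1)\, ,\qquad|\bar w_k-w_k|\le C'\sqrt s+o_k(1)\, .
\end{equation}
The constant $C'$ is independent of $k$ and $s$.
\medskip

\textbf{Step 3.} Consider the annulus
\begin{equation*}
A_k:=\{x\in X_k:\ r+\delta\le\dist_k(x,x_k)\le r+2\delta\}\subset B_{1/2}(x_k)\, .
\end{equation*}
For large $k$ and $x\in A_k$ we have $|\varphi_kx|>r$, so that $w_k(x)=v_k(\psi_k\varphi_kx)$. Hence $|w_k-v_k|\le o_k(1)$ on $A_k$. Combining this with \eqref{eq:wbar}, \eqref{eq:sob2} and \eqref{eq:unif}, we get
\begin{equation}\label{eq:close}
\limsup_{s\downarrow0}\ \limsup_{k\to\infty}\int_{A_k}|\bar w_k-u_k|^p\di\meas_k\le C(N,p)\,t^{p/2}\, .
\end{equation}

Let $\chi_k:X_k\to[0,1]$ be $\delta^{-1}$-Lipschitz, equal to $1$ on $B_{r+\delta}(x_k)$ and to $0$ outside $B_{r+2\delta}(x_k)$. The map $\chi_k\bar w_k+(1-\chi_k)u_k$ takes values in $\cK_k$ and is a competitor for $u_k$. By minimality and \eqref{eq:leibniz},
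\begin{align*}
\int_{B_{r+\delta}(x_k)}g_k^p\di\meas_k\le{}&\int_{B_{r+\delta}(x_k)}(\lip\bar w_k)^p\di\meas_k\\
&+3^p\int_{A_k}\left((\lip\bar w_k)^p+g_k^p+\delta^{-p}|\bar w_k-u_k|^p\right)\di\meas_k\, .
\end{align*}
We let first $k\to\infty$ and then $s\downarrow0$, using \eqref{eq:wbar}, \eqref{eq:close} and the fact that spheres about the vertex are $\meas$-negligible. Next we let $L$ decrease pointwise to $\Lambda$, which is possible since $\Lambda$ is bounded and upper semicontinuous.

Write $S_\delta:=\{r<|y|\le r+2\delta\}$. On $S_\delta$ we have $\Lambda\le G_t$, and on $B_r$ we use \eqref{eq:coneest}. The result is
\begin{equation}\label{eq:almost}
\mu(B_r)\le\frac{r^N}{\beta}\int_ZG_t^p(r,z)\di\nu+3^p\int_{S_\delta}G_t^p\di\meas+3^p\mu(S_\delta)+C(N,p)\,\delta^{-p}t^{p/2}\, .
\end{equation}
The measure $\mu$ and the function $g$ were fixed in Step 1. So \eqref{eq:almost} holds for all admissible $t$, $r$ and $\delta$.
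\medskip

\textbf{Step 4.} Since $G_t\to g$ in $L^p(\Cone)$, there is a sequence $t_j\downarrow0$ such that $G_{t_j}(r,\cdot)\to g(r,\cdot)$ in $L^p(\nu)$ for almost every $r$. For such $r$, take $t=t_j\to0$ in \eqref{eq:almost}, and then let $\delta\downarrow0$. The sets $S_\delta$ decrease to the empty set, so
\begin{equation*}
\beta\,\mu(B_r)\le r^N\int_Zg^p(r,z)\di\nu(z)\qquad\text{for a.e. $r\in(0,1/2)$}\, .
\end{equation*}
The function $F(r):=\mu(B_r)$ is non-decreasing. By \eqref{eq:mu}, it satisfies $F'(r)\ge r^{N-1}\int_Zg^p(r,z)\di\nu$ almost everywhere. Hence
\begin{equation*}
\beta F(r)\le rF'(r)\qquad\text{for a.e. $r\in(0,1/2)$}\, .
\end{equation*}
The increment of the monotone function $\log F$ is at least the integral of its derivative. Thus $F(r)\le(2r)^\beta F(1/2)\le(2r)^\beta$ for all $r<1/2$. Letting $r\downarrow\vartheta$ gives $\mu(\overline B_\vartheta)\le(2\vartheta)^\beta$. This contradicts \eqref{eq:mulower} and \eqref{eq:theta}.
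\end{proof}

\section{H\"older continuity}

It remains to count the scales at which Proposition \ref{prop:decay} does not apply.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Remark \ref{rm:convex} and by scaling, we may assume that $Y=\cK$, $R=1$ and $K=-1$. The Bishop-Gromov inequality provides $v_1=v_1(N,v_0)>0$ such that
\begin{equation}\label{eq:lowervol}
\cV(x,r)\ge v_1\qquad\text{for all $x\in B_2(x_0)$ and $0<r\le1$}\, .
\end{equation}
Below, $C$ depends only on $N$, $p$ and $v_0$. Set $I:=\fint_{B_4(x_0)}|u-o|^p\di\meas$. By Lemma \ref{lem:cacc},
\begin{equation*}
\int_{B_3(x_0)}g_u^p\di\meas\le CI\, .
\end{equation*}

\textbf{Step 1.} We claim that
\begin{equation}\label{eq:morrey}
\int_{B_r(x)}g_u^p\di\meas\le CI\,r^{N-p+p\alpha}\qquad\text{for all $x\in B_2(x_0)$ and $0<r\le1$}\, .
\end{equation}
If $p>N$, this is immediate with $\alpha:=1-N/p$.

Let $p\le N$, and let $\eps$ be given by Proposition \ref{prop:decay} for the constant $v_1$. Put $r_j:=\vartheta^j$ for $j\ge0$, and $J:=1+2\log\eps/\log\vartheta$. At most $J$ indices satisfy $r_j>\eps^2$. Moreover, each positive number lies in at most $J$ of the intervals $[\eps r_j,r_j/\eps]$. Since $\cV(x,\cdot)$ is monotone with values in $[0,1]$,
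\begin{equation*}
\sum_{j\ge0}\big(\cV(x,\eps r_j)-\cV(x,r_j/\eps)\big)\le J\, .
\end{equation*}
Therefore \eqref{eq:good} holds at the scale $r_j$ for all but at most $J+J/\eps$ indices. At those scales we apply \eqref{eq:decay}. At the exceptional scales we only use that the energy is monotone in the radius. This proves \eqref{eq:morrey} for $r=r_j$, and hence for every $r\le1$.
\medskip

\textbf{Step 2.} By \eqref{eq:poincare}, \eqref{eq:lowervol} and \eqref{eq:morrey},
\begin{equation}\label{eq:campanato}
\fint_{B_r(x)}|u-u_{B_r(x)}|\di\meas\le CI^{1/p}r^\alpha\qquad\text{for all $x\in B_2(x_0)$ and $0<r\le1$}\, .
\end{equation}
Summing over dyadic radii and using volume doubling, we see that $u_{B_r(x)}$ converges as $r\downarrow0$. The limit $\bar u(x)$ satisfies
\begin{equation*}
|\bar u(x)-u_{B_r(x)}|\le CI^{1/p}r^\alpha\, ,
\end{equation*}
and $\bar u=u$ almost everywhere by Lebesgue's theorem.

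If $r:=\dist(x,y)\le1/2$, then \eqref{eq:campanato} and doubling give $|u_{B_r(y)}-u_{B_{2r}(x)}|\le CI^{1/p}r^\alpha$. Hence $|\bar u(x)-\bar u(y)|\le CI^{1/p}r^\alpha$. For the remaining pairs $x,y\in B_1(x_0)$ we chain along geodesics through $x_0$. This proves \eqref{eq:main}. The original target is closed in $\cK$, so the continuous map $\bar u$ takes values in it.
\end{proof}

\section{A discontinuous minimizer on a bi-Lipschitz copy of $\R^n$}

The proof of Lemma \ref{lem:cone} uses the Pythagorean relation between radial and tangential lengths. We now replace this relation with a maximum, and the conclusion fails. The example combines a radial anisotropy in the spirit of De Giorgi \cite{DG68} with the matrix-valued spherical harmonic used by \v Sver\'ak-Yan \cite{SY02}.

\begin{proof}[Proof of Theorem \ref{thm:example}]
Write $r=|x|$ and $\theta=x/|x|$, and set
\begin{equation*}
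a:=\frac{2n}{(n-2)(n-p)}\, .
\end{equation*}
On $\R^n\setminus\{0\}$ consider the continuous family of norms
\begin{equation*}
\|\xi\|_x:=\max\left\{a^{-1}|\xi\cdot\theta|,\ |\xi-(\xi\cdot\theta)\theta|\right\}.
\end{equation*}
The induced length distance extends to a geodesic distance $\dist$ on $\R^n$, which is bi-Lipschitz to the Euclidean one.

Let $V$ be the space of traceless symmetric $n\times n$ matrices with the trace norm $|\cdot|_1$, and write $\langle S,T\rangle:=\operatorname{tr}(ST)$. Up to the choice of representatives, Sobolev maps into $V$ are the usual $W^{1,p}_{\rm loc}$ maps, and
\begin{equation*}
g_w(x)=\max\{|\partial_\xi w(x)|_1:\ \|\xi\|_x\le1\}\qquad\text{for a.e. $x$}\, .
\end{equation*}

Define $u(x):=\theta\otimes\theta-\frac1n\mathrm{Id}$. This map is bounded, belongs to $W^{1,p}_{\rm loc}$ since $p<n$, and has no representative continuous at the origin. For a unit vector $e\perp\theta$ we have $r\partial_eu=\theta\otimes e+e\otimes\theta$, while $\partial_ru=0$. Hence $g_u=2/r$.

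Let $e_1,\dots,e_{n-1}$ be an orthonormal basis of $\theta^\perp$. For each $i$ and each sign, the vector $e_i\pm a\theta$ has norm one for $\|\cdot\|_x$, and the matrix
\begin{equation*}
T_i^\pm:=\theta\otimes e_i+e_i\otimes\theta\mp(\mathrm{Id}-\theta\otimes\theta-e_i\otimes e_i)
\end{equation*}
has operator norm one. So every Sobolev map $w$ satisfies
\begin{equation*}
g_w\ge\langle T_i^\pm,\partial_{e_i}w\pm a\,\partial_rw\rangle\, .
\end{equation*}
We average over the signs and over $i$. Since $\partial_rw$ is traceless, the result is
\begin{equation*}
g_w\ge\ell(w):=\frac1{n-1}\left(r\sum_{i=1}^{n-1}\langle\partial_{e_i}u,\partial_{e_i}w\rangle+a(n-2)\langle u,\partial_rw\rangle\right).
\end{equation*}
Moreover $\ell(u)=2/r=g_u$.

The entries of $u$ are spherical harmonics of degree two, so $-\Delta_{S^{n-1}}u=2nu$. For $\psi\in C_c^\infty(\R^n;V)$, integration by parts in polar coordinates gives
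\begin{equation*}
\int r^{1-p}\ell(\psi)\di x=\frac{2n-a(n-2)(n-p)}{n-1}\int r^{-p}\langle u,\psi\rangle\di x=0\, .
\end{equation*}
There is no boundary term at the origin because $p<n$. Since $r^{1-p}\in L^{p/(p-1)}_{\rm loc}$, the identity extends to all $\psi\in W^{1,p}$ with compact support.

Finally, let $w$ agree with $u$ outside a compact set $F$. By convexity,
\begin{equation*}
\int_F(g_w^p-g_u^p)\di x\ge p\int_Fg_u^{p-1}(g_w-g_u)\di x\ge p\,2^{p-1}\int r^{1-p}\ell(w-u)\di x=0\, .
\end{equation*}
Thus $u$ is a $p$-minimizer.
\end{proof}

\end{document}
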